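\documentclass[11pt,oneside,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ext}{\mathcal{E}_{\mathrm{ext}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

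\title[The range of the trace operator]{On the range of the trace operator\\for manifold-valued Sobolev maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which boundary data admit a $W^{1,p}$ extension with values in a compact manifold $N$, and we compute the least energy of an extension up to constants. The result holds for every $p\ge2$ when $N$ is a sphere, a Lie group or any other compact symmetric space, and for every $N$ with finite fundamental group when $p<4$. For simply connected targets and non-integer $p$, the analytical obstruction reduces to one requirement: the pullbacks of finitely many closed $j$-forms must belong to $W^{-j/p,p/j}$. At certain integer exponents, which we identify, one further term is needed. Among formal manifolds, the criterion is valid in all dimensions and for all non-integer exponents exactly when the target is scalable in the sense of Berdnikov and Manin.

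\medskip
\noindent{\it 2020 Mathematics Subject Classification:} 46T10, 46E35, 55S35, 55P62

\smallskip
\noindent{\it Keywords and phrases:} Trace operator, extension of functions, manifold constraint, distributional Jacobian, scalable space
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Variational problems on perforated domains are commonly treated by filling the holes, and a Sobolev map can be continued into a hole precisely when its trace can. For unconstrained maps this is always possible, since the traces of $W^{1,p}$ form the space $W^{1-1/p,p}$ \cite{Ga57}. The situation changes when the values must lie in a compact manifold $N$, such as $\Sp^2$ in micromagnetics or $\SO(3)$ in Cosserat elasticity. Gavioli, Happ and Pagliari \cite{GHP} constructed extensions on perforated domains for $\lfloor p-1\rfloor$-connected targets. Their search for necessary conditions \cite[Section~4]{GHP} leads to a basic question, which goes back to Hardt and Lin \cite{HL87}:
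\begin{center}
\it Which maps in $W^{1-1/p,p}(\p M;N)$ are traces of $N$-valued $W^{1,p}$ maps,\\ and how much energy does the extension cost?
\end{center}

Two kinds of local obstruction are known. The first is topological, and comes from singularities of the datum that carry a nontrivial element of $\pi_{\lfloor p-1\rfloor}(N)$ \cite{HL87,BD95}. The second is analytical, and affects even strong limits of smooth maps. For $p<\dim M$, it occurs when one of the groups $\pi_1(N),\dots,\pi_{\lfloor p-1\rfloor}(N)$ is infinite \cite{BD95,Be14}, and when $p$ is an integer and $\pi_{p-1}(N)\neq0$ \cite{MiVS21}. Van Schaftingen \cite{VS24a} settled when the trace operator is onto, and described its range for all targets that have no analytical obstruction.

Much less is known when an analytical obstruction is present. The traces of circle-valued maps are the maps $e^{i\varphi}$ with $\varphi\in W^{1-1/p,p}$ \cite[Theorem~11.2]{BrMi21}. For general targets there are characterizations by Isobe \cite{Is03} and by Mazowiecka and Van Schaftingen \cite{MaVS23}. Both are phrased in terms of other nonlinear extension problems: penalized ones in the first case, and problems on all Lipschitz simplicial complexes in the second (see the account in \cite{VS24b}). To our knowledge, no criterion in terms of a norm of the datum has been available, even for $N=\Sp^2$ and $p\ge3$.

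Our main result, Theorem~\ref{thm:main}, provides such a criterion. Let $N$ be simply connected and \emph{scalable} (see Section~\ref{subsec:scal}); spheres and all simply connected compact symmetric spaces are examples. Let $p>2$ be a non-integer. We prove that a map $u\colon\R^{d-1}\to N$ without topological singularities satisfies
\begin{equation}\label{eq:intro}
\inf\bigg\{\int_{\R^d_+}|DU|^p:\ U\colon\R^d_+\to N,\ \Tr U=u\bigg\}
\simeq [u]_{W^{1-1/p,p}}^p+\sum_{1\le j\le p-1}\ \sum_{\omega\in\cB_j}\|u^*\omega\|_{W^{-j/p,p/j}}^{p/j}.
\end{equation}
Here $\cB_j$ is a set of closed forms representing a basis of $H^j(N;\R)$, and $u^*\omega$ is the distributional pullback, or Jacobian. In particular, $u$ is a trace if and only if it has no topological singularities and the right-hand side is finite.

The analytical obstruction is thus detected by real cohomology alone. For $N=\Sp^2$ and $p>4$, for instance, the infinite group $\pi_3(\Sp^2)$ imposes no further condition. Formula \eqref{eq:intro} also holds for an integer $p$ if $\pi_{p-1}(N)$ injects into real homology. At the other integer exponents we add one term and again obtain a full characterization. For a given $p$ only the $\lfloor p\rfloor$-skeleton of $N$ has to be scalable, which is automatic if $p<4$. Theorem~\ref{thm:sharp} shows that neither the scalability assumption nor the additional term can be dropped. For example, for non-integer $5<p<d$ the Jacobian criterion holds for the connected sum of three copies of $\mathbb{CP}^2$ and fails for four copies.

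The extension is built skeleton by skeleton on a generic Whitney decomposition, and completed by homogeneous extension. This framework comes from \cite{Be91,VS24a}. Correcting a map on one skeleton, with estimates, so that it extends to the next is an idea from quantitative topology \cite{CDMW,Ma19}, and the geometric input that we need is due to Berdnikov and Manin \cite{BM22}. The new point is the control of the corrections across scales. The correction on a $j$-dimensional cell is the sum of all the obstructions that lie below it. By Stokes' theorem, its homological part is controlled by the Jacobians of $u$. The rest is cheap, because in a scalable manifold the sum of $L^{j+1}$ homologically trivial $j$-spheres of unit size can be represented with Lipschitz constant of order $L$. The gain of one power over $L^j$ makes a Hardy inequality converge exactly when $j+1<p$. A similar mechanism determines the higher iterated integrals of a rough path \cite{Ly98}.

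\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects the topological and analytical tools and defines the quantities attached to a boundary datum. In Section~\ref{sec:main} we state and prove the characterization, and apply it to the filling of a hole. Section~\ref{sec:sharp} concerns its sharpness, and Section~\ref{sec:concl} lists what remains open. The estimates on homotopy groups are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and setting}
Throughout the paper
\[
d\ge2,\qquad n\coloneqq d-1,\qquad 2\le p<\infty,\qquad k\coloneqq\min\{\lfloor p\rfloor,d\}.
\]
For $1<p<2$ the trace operator is always onto \cite{HL87}. The target $N\subset\R^l$ is a smooth, compact, connected manifold without boundary. We fix $\delta>0$ such that the nearest point projection $\Pi$ onto $N$ is smooth on the closure of the $\delta$-neighborhood $N_\delta$. Constants $C$ depend only on $d$, $p$, $N$ and on auxiliary objects that are fixed once and for all.

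For $0<R\le\infty$ we set $Q_R\coloneqq(-R,R)^n$ and $Q_R^+\coloneqq Q_R\times(0,R)$. The space $W^{1,p}(Q_R^+;N)$ consists of the weakly differentiable $N$-valued maps with $DU\in L^p$, and $W^{1-1/p,p}(Q_R;N)$ of the measurable $N$-valued maps with
\[
[u]_R^p\coloneqq\int_{Q_R}\int_{Q_R}\frac{|u(x)-u(y)|^p}{|x-y|^{n+p-1}}\,\dd x\,\dd y<\infty .
\]
For $R=\infty$ these are homogeneous spaces. With $\inf\emptyset=\infty$, the \emph{extension energy} is
\[
\Ext(u;R)\coloneqq\inf\bigg\{\int_{Q_R^+}|DU|^p:\ U\in W^{1,p}(Q_R^+;N),\ \Tr U=u\text{ on }Q_R\bigg\}.
\]
We use two standard facts, both proved by mollifying and projecting \cite{SU83,BN95}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $2\le m\le p$ and the trace of $w\in W^{1,p}(B^m;N)$ belongs to $W^{1,p}(\Sp^{m-1};N)$, then this trace is null-homotopic.
\item\label{F2} A continuous map $f\in W^{1,j}(\Sp^j;N)$ with $\|Df\|_{L^j}$ small enough is null-homotopic.
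\end{enumerate}

\subsection{Scalable spaces and the size of homotopy classes}\label{subsec:scal}
A simply connected finite complex $Y$ is \emph{formal} if its minimal model is also a model of its cohomology algebra \cite{Su77,FHT}. It is \emph{scalable} if it is formal and the following holds: for an unbounded increasing sequence of integers $\ell$, with bounded ratios between consecutive terms, there are $C\ell$-Lipschitz maps $r_\ell\colon Y\to Y$ that induce multiplication by $\ell^i$ on each $H^i(Y;\R)$. We recall the following from \cite[Theorems~A and~B]{BM22}.

\begin{theorem}[Berdnikov--Manin]\label{thm:BM}
If $Y$ is scalable, every null-homotopic $L$-Lipschitz map $\Sp^j\to Y$ has a $C(j,Y)(L+1)$-Lipschitz null-homotopy. Simply connected compact symmetric spaces are scalable. Scalability is invariant under rational homotopy equivalence, and passes to products, wedge sums and skeleta.
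\end{theorem}

Let $N$ be simply connected. We fix a smooth triangulation and denote its $k$-skeleton by $N^{(k)}$. We also fix $y_0\in N$. For $\alpha\in\pi_j(N)$, let $\|\alpha\|$ be the infimum of the Lipschitz constants of the maps $([0,1]^j,\p[0,1]^j)\to(N,y_0)$ in the class $\alpha$. Clearly $\|{-\alpha}\|=\|\alpha\|$. Placing two rescaled cubes along the diagonal gives $\|\alpha+\beta\|\le\|\alpha\|+\|\beta\|$. Maps with small image are null-homotopic, so there is $c_0>0$ such that
\begin{equation}\label{eq:gap}
\|\alpha\|\ge c_0\quad\text{for }\alpha\ne0,\qquad \|[f]\|\le C\Lip f\quad\text{for }f\colon\Sp^j\to N .
\end{equation}
We write $\Hur\colon\pi_j(N)\to H_j(N;\R)$ for the real Hurewicz homomorphism, and fix a norm on $H_j(N;\R)$. Scalability enters our construction only through the next lemma, which is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:top}
Let $N$ be simply connected, let $N^{(k)}$ be scalable, and let $1\le j\le k-1$.
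\begin{enumerate}[label=(\roman*)]
\item\label{top1} Every null-homotopic $L$-Lipschitz map $\Sp^j\to N$ has a $CL$-Lipschitz extension $B^{j+1}\to N$.
\item\label{top2} For every finite sum $\alpha=\sum_i\alpha_i$ in $\pi_j(N)$,
\[
\|\alpha\|\le C\Big(\sum_i\|\alpha_i\|^{j+1}\Big)^{1/(j+1)}+C|\Hur\alpha|^{1/j}.
\]
If $\Hur$ is injective on $\pi_j(N)$, the first term can be omitted.
\item\label{top3} Every continuous $f\in W^{1,j}(\Sp^j;N)$ satisfies $\|[f]\|\le C\|Df\|_{L^j}$.
\end{enumerate}
\end{lemma}

\subsection{Faces and Hardy inequalities}
For $0\le j\le n$, a \emph{$j$-face} is a closed cube $\sigma=x+t[0,1]^I\subset\R^n$, where $I\subset\{1,\dots,n\}$ has $j$ elements. It is considered together with its corner $x_\sigma=x$ and its size $t_\sigma=t>0$, and is oriented by the order of the coordinates. The words ``almost every face'' refer to the Lebesgue measure in $(x,t)\in\R^d_+$. For a function $g$ on $\R^d_+$ we write $g(\sigma)\coloneqq g(x_\sigma,t_\sigma)$.

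We write $\rho\preceq\sigma$ if $\rho$ is one of the $2^{ij}$ dyadic subcubes of $\sigma$ of size $2^{-i}t_\sigma$, for some $i\ge0$. The \emph{lid} of height $s$ over $\sigma$ is
\[
L_s(\sigma)\coloneqq(\sigma\times\{s\})\cup(\p\sigma\times[0,s]),\qquad L(\sigma)\coloneqq L_{t_\sigma}(\sigma).
\]
Lids, and boundaries of boxes $\sigma\times[s,t]$, are oriented so that the top has the orientation of $\sigma$.

For a Borel function $g\ge0$ on $\R^d_+$ we define, with $\sigma=x+t[0,1]^I$,
\begin{align*}
\mathsf Sg(x,t)&\coloneqq\sum_{z\in\{0,1/2,1\}^n}\big(g(x+tz,t)+g(x+tz,t/2)\big),\\
\mathsf L_jg(x,t)&\coloneqq\frac1t\max_{\#I=j}\Big(\int_{L(\sigma)}g^j\,\dd\mathcal H^j\Big)^{1/j},\\
\mathsf H_jg(x,t)&\coloneqq\frac1t\max_{\#I=j}\Big(\sum_{\rho\preceq\sigma}\big(t_\rho\, g(\rho)\big)^{j+1}\Big)^{1/(j+1)}.
\end{align*}

\begin{lemma}\label{lem:hardy}
The operator $\mathsf S$ is bounded on $L^p(\R^d_+)$. So is $\mathsf L_j$ if $1\le j<p$, and so is $\mathsf H_j$ if $j+1<p$. If $j+1\le p$ and $g\in L^p(\R^d_+)$, then
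\begin{equation}\label{eq:summable}
\sum_{\rho\preceq\sigma}\big(t_\rho\, g(\rho)\big)^p<\infty\qquad\text{for almost every $j$-face }\sigma .
\end{equation}
\end{lemma}

\begin{proof}
For $z\in\R^n$ and $\theta>0$, the function $(x,t)\mapsto g(x+tz,\theta t)$ has $L^p$ norm $\theta^{-1/p}\|g\|_{L^p}$. This settles the case of $\mathsf S$. Minkowski's inequality in $L^{p/j}$ and in $L^{p/(j+1)}$ gives
\[
\|\mathsf L_jg\|_{L^p}^j\le C\|g\|_{L^p}^j\int_0^1\theta^{-j/p}\,\dd\theta,\qquad
\|\mathsf H_jg\|_{L^p}^{j+1}\le C\|g\|_{L^p}^{j+1}\sum_{i\ge0}2^{ij}\,2^{-i(j+1)}\,2^{i(j+1)/p},
\]
and these are finite in the stated ranges. Finally, the integral of the sum in \eqref{eq:summable} over $\R^n\times(T,2T)$ is at most
\[
(2T)^p\sum_{i\ge0}2^{i(j+1-p)}\int_{2^{-i}T}^{2^{1-i}T}\int_{\R^n}g^p\le(2T)^p\|g\|_{L^p}^p.\qedhere
\]
\end{proof}

\subsection{Topological singularities and Jacobians}\label{subsec:jac}
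Let $u\in W^{1-1/p,p}(Q_R;N)$. We fix a nonnegative $\phi\in C_c^\infty(Q_1)$ with unit integral, and consider the unconstrained extension
\[
v(x,t)\coloneqq\int\phi(y)\,u(x+ty)\,\dd y .
\]
If $x+2tQ_1\subset Q_R$, let $t\,h(x,t)$ be the average of $|u(y)-u(z)|$ over $y,z\in x+2tQ_1$. Otherwise let $h(x,t)=0$. Jensen's inequality and Fubini's theorem give $\|h\|_{L^p}\le C[u]_R$. Whenever $x+2tQ_1\subset Q_R$, we have
\begin{equation}\label{eq:h}
|Dv|+t^{-1}\dist(v,N)\le Ch(x,t)\qquad\text{on }(x+t[0,1]^n)\times[t/2,t].
\end{equation}
Hence almost every $j$-face $\sigma\subset Q_R$ has the following properties for all small $s>0$.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} If $j\le p-1$, then $v(\sigma\times(0,s])\subset N_\delta$. This follows from \eqref{eq:summable} and \eqref{eq:h}.
\item\label{G2} If $j<p-1$, then $v$ extends continuously to $\sigma\times[0,s]$, with boundary values $u$. This follows from the theorems of Fubini and Morrey.
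\end{enumerate}

\begin{definition}\label{def:sing}
The map $u$ \emph{has no topological singularities} in $Q_R$ if, for almost every $k$-face $\tau\subset Q_R$, the map $\Pi\circ v(\cdot,s)|_{\p\tau}$ is null-homotopic for small $s$.
\end{definition}

For non-integer $p$ this just says that the continuous map $u|_{\p\tau}$ is null-homotopic. The condition is automatic if $u$ is continuous, if $\pi_{k-1}(N)=0$, or if $p\ge d$.

Next we recall the distributional Jacobian (cf.\ \cite{BBM05,BNg11}). Let $\omega$ be a smooth closed $j$-form on $N$, with $1\le j\le k-1$. Fix a smooth compactly supported form $\bar\omega$ on $\R^l$ that equals $\Pi^*\omega$ on $N_\delta$. For a test $(n-j)$-form $\zeta$ on $Q_R$ we set
\begin{equation}\label{eq:jac}
\langle u^*\omega,\zeta\rangle\coloneqq\int_{Q_R^+}V^*\dd\bar\omega\wedge Z+(-1)^j\,V^*\bar\omega\wedge\dd Z .
\end{equation}
Here $Z$ is a smooth extension of $\zeta$ with compact support in $Q_R\times[0,R)$, and $V$ is an $\R^l$-valued $W^{1,p}$ extension of $u$ near that support. The half-space is oriented so as to induce the usual orientation on $\R^n$. For smooth $V$, the right-hand side equals $\int V(\cdot,0)^*\bar\omega\wedge\zeta$. Since $j+1\le p$, it is continuous with respect to $V\in W^{1,p}$. By density, $u^*\omega$ is independent of $V$ and $Z$, depends continuously on $u$, and is the distributional limit of $v(\cdot,s)^*\bar\omega$ as $s\to0$. In particular, it is the pointwise pullback when $u\in W^{1,j}_{\mathrm{loc}}$.

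\begin{lemma}\label{lem:faces}
Fix $t>0$ and $I$ with $\#I=j$, and let $\sigma=x+t[0,1]^I\subset Q_R$. The limit
\[
\int_\sigma u^*\omega\coloneqq\lim_{s\to0}\int_{\sigma\times\{s\}}v^*\bar\omega
\]
exists for almost every $x$ and in $L^1_{\mathrm{loc}}$. As a distribution in $x$, it is the convolution of the coefficient $(u^*\omega)_I$ with the measure $\mathcal H^j$ on $-t[0,1]^I$. Moreover, $u^*\omega$ is closed if and only if $\int_{\p\tau}u^*\omega=0$ for almost every $(j+1)$-face $\tau$. This is the case when $u$ has no topological singularities.
\end{lemma}

\begin{proof}
By Stokes' theorem, the integrals at heights $s'<s$ differ by at most
\[
C\int_{\sigma\times(0,s)}|Dv|^{j+1}+C\int_{\p\sigma\times(0,s)}|Dv|^j .
\]
This decreases to zero with $s$, almost everywhere and in $L^1_{\mathrm{loc}}$. The limit is identified by the convergence $v(\cdot,s)^*\bar\omega\to u^*\omega$. Consequently, for $\tau=x+t[0,1]^J$, the function $x\mapsto t^{-j-1}\int_{\p\tau}u^*\omega$ is the convolution of $(\dd u^*\omega)_J$ with a probability measure that concentrates at the origin as $t\to0$. This gives the equivalence.

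If $u$ has no topological singularities, then $v(\cdot,s)|_{\p\tau}$ is null-homotopic in $N_\delta$ for small $s$. This follows from \ref{G1} if $j+1<k$, and from Definition~\ref{def:sing} if $j+1=k$. As $\bar\omega$ is closed in $N_\delta$, the integral over $\p\tau$ vanishes.
\end{proof}

\subsection{The energy of a boundary datum}
For each $j$ we fix a finite set $\cB_j$ of closed forms representing a basis of $H^j(N;\R)$. With $[\,\cdot\,]$ denoting the Gagliardo seminorm, we define
\begin{gather*}
\|u^*\omega\|_{W^{-j/p,p/j}(Q_R)}\coloneqq\sup\big\{\langle u^*\omega,\zeta\rangle:\ \zeta\in C_c^\infty(Q_R),\ [\zeta]_{W^{j/p,p/(p-j)}(\R^n)}\le1\big\},\\
\cJ(u;R)\coloneqq[u]_R^p+\sum_{j=1}^{k-1}\sum_{\omega\in\cB_j}\|u^*\omega\|_{W^{-j/p,p/j}(Q_R)}^{p/j}.
\end{gather*}

We call $p$ \emph{exceptional} if $p$ is an integer, $p\le d$, and $\Hur$ is not injective on $\pi_{p-1}(N)$. In this case we need one more quantity. For almost every $(p-1)$-face $\sigma\subset Q_R$ and small $s$, the map $\Pi\circ v$ is continuous on $L_s(\sigma)$, by \ref{G1} and \ref{G2}. A continuous map $w\colon\sigma\to N$ with $w=u$ on $\p\sigma$ is said to be \emph{homotopic to $u$} if, for small $s$, the maps $w$ and $\Pi\circ v|_{L_s(\sigma)}$ together form a null-homotopic map on $\p(\sigma\times[0,s])$. For continuous $u$ this is the usual homotopy relative to $\p\sigma$. We set
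\begin{gather*}
\mathfrak m(u,\sigma)\coloneqq\inf\Big\{\int_\sigma|Dw|^{p-1}:\ w\in W^{1,p-1}(\sigma;N)\text{ is continuous and homotopic to }u\Big\},\\
\cM(u;R)\coloneqq\sum_{\#I=p-1}\iint\mathfrak m\big(u,x+t[0,1]^I\big)^{p/(p-1)}\,\frac{\dd x\,\dd t}{t^p}.
\end{gather*}
The integral runs over the faces in $Q_R$ with $t<R$. We read it as an upper integral, so that measurability is not an issue. For $p=2$, $\mathfrak m$ is the distance between the endpoints of a lifting, so $\cM$ is a higher-dimensional analogue of the Gagliardo energy of a lifting. Finally,
\[
\cE(u;R)\coloneqq\begin{cases}\cJ(u;R)+\cM(u;R)&\text{if $p$ is exceptional,}\\ \cJ(u;R)&\text{otherwise.}\end{cases}
\]
Under dilations of the domain, $\cJ$, $\cM$ and $\Ext$ are all homogeneous of degree $d-p$.

\section{Characterization of the traces when $N^{(k)}$ is scalable}\label{sec:main}

\begin{theorem}\label{thm:main}
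Let $N$ be simply connected, let $N^{(k)}$ be scalable, and let $0<R\le\infty$. There is a constant $C$, independent of $R$ and $u$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{main1} If $u$ is the trace of a map in $W^{1,p}(Q_{2R}^+;N)$, then $u$ has no topological singularities in $Q_R$ and
\[
\cE(u;R)\le C\,\Ext(u;2R).
\]
\item\label{main2} If $u\in W^{1-1/p,p}(Q_{8R};N)$ has no topological singularities, then
\[
\Ext(u;R)\le C\,\cE(u;8R).
\]
\end{enumerate}
In particular, $u\in W^{1-1/p,p}(\R^{d-1};N)$ is the trace of a map in $W^{1,p}(\R^d_+;N)$ if and only if it has no topological singularities and $\cE(u;\infty)<\infty$. In that case $\Ext(u;\infty)$ is comparable to $\cE(u;\infty)$.
\end{theorem}

We comment on the statement and draw some consequences before turning to the proof.

\begin{remark}\label{rmk:targets}
By Theorem~\ref{thm:BM}, the skeleton $N^{(k)}$ is scalable for every $p$ if $N$ is scalable. It is also scalable whenever $\pi_i(N)$ is finite for $2\le i\le k/2$. Indeed, by the rational Hurewicz theorem, $N^{(k)}$ is then rationally equivalent to a wedge of spheres. In particular, \emph{every} simply connected target is allowed if $p<4$ or $d\le3$.
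\end{remark}

\begin{remark}
If $\pi_2(N),\dots,\pi_{k-2}(N)$ are finite and $\pi_{k-1}(N)=0$, then $\cE(u;R)=[u]_R^p$ and there are no topological singularities. We recover, for simply connected targets, the surjectivity theorem of \cite{VS24a}. In general the Jacobian terms are not controlled by $[u]_R^p$. An $L$-Lipschitz map on $Q_1$ has $[u]_1^p\le CL^{p-1}$. If it covers a homologically nontrivial $j$-sphere periodically, with degree $L^j$ per unit $j$-cube, its Jacobian term is of order $L^p$. This is the obstruction of \cite{Be14}.
\end{remark}

\begin{corollary}\label{cor:sphere}
Let $2\le m\le d-1$ and $p\ge m+1$, let $\omega$ be the volume form of $\Sp^m$, and let $u\in W^{1-1/p,p}(\R^{d-1};\Sp^m)$.
\begin{enumerate}[label=(\roman*)]
\item If $p<m+2$, then $u$ is a trace if and only if $u^*\omega$ is closed and belongs to $W^{-m/p,p/m}$.
\item If $p$ is not an integer, then $u$ is a trace if and only if it has no topological singularities and $u^*\omega\in W^{-m/p,p/m}$.
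\end{enumerate}
\end{corollary}

\begin{proof}
In both cases $p$ is not exceptional. If $p<m+2$, then $k=m+1$, and $\int_{\p\tau}u^*\omega$ is a fixed nonzero multiple of the degree of $\Pi\circ v(\cdot,s)|_{\p\tau}$ for small $s$. By Lemma~\ref{lem:faces}, $u$ then has no topological singularities exactly when $u^*\omega$ is closed.
\end{proof}

\begin{corollary}\label{cor:cover}
Let the universal covering of $N$ be a Riemannian covering $\pi\colon N_0\times\R^m\to N$, where $m\ge0$ and $N_0$ is a point or satisfies the assumptions of Theorem~\ref{thm:main}. Then $u\colon\R^{d-1}\to N$ is a trace if and only if $u=\pi\circ(u_0,\varphi)$, where $[\varphi]_\infty<\infty$, the map $u_0$ has no topological singularities, and $\cE(u_0;\infty)<\infty$.
\end{corollary}

\begin{proof}
Since $p\ge2$, a $W^{1,p}$ map from a bounded simply connected domain to $N$ has a $W^{1,p}$ lifting with the same energy, unique up to deck transformations \cite{BC07}. By exhaustion, the same holds on $\R^d_+$. The traces are therefore the projections of the traces of maps into $N_0\times\R^m$. We apply Theorem~\ref{thm:main} to the first component and the linear theory to the second.
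\end{proof}

Corollary~\ref{cor:cover} applies for all $p\ge2$ to compact symmetric spaces and to the manifolds that they cover, such as $\mathbb{RP}^2$, $\SO(3)$ and its quotients by finite subgroups. For $2\le p<4$ it applies to every target with finite fundamental group.

For data with a full derivative, the estimate of the linear theory survives the constraint.

\begin{corollary}
Let $N$ be as in Theorem~\ref{thm:main}, let $p<d$ be non-exceptional, and let $p_*\coloneqq p(d-1)/d$. Every $u\colon\R^{d-1}\to N$ with $Du\in L^{p_*}$ and without topological singularities has an extension $U\colon\R^d_+\to N$ such that $\|DU\|_{L^p}\le C\|Du\|_{L^{p_*}}$.
\end{corollary}

\begin{proof}
We have $p_*>p-1$. The Sobolev embeddings give $[u]_\infty\le C\|Du\|_{L^{p_*}}$ and, for $j\le p-1$, $\|\zeta\|_{L^{p_*/(p_*-j)}}\le C[\zeta]_{W^{j/p,p/(p-j)}}$. Since $|u^*\omega|\le C|Du|^j$, we get $\cJ(u;\infty)\le C\|Du\|_{L^{p_*}}^p$.
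\end{proof}

\subsection{Proof of the necessity}
This part uses no assumption on the topology of $N$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\ref{main1}]
By monotone convergence we may assume that $R<\infty$. Let $U\in W^{1,p}(Q_{2R}^+;N)$ have trace $u$. The linear theory gives $[u]_R\le C\|DU\|_{L^p}$.

\smallskip\noindent\textit{Step 1: the Jacobians.}
Let $\omega\in\cB_j$, $q=p/j$ and $q'=p/(p-j)$, and let $\zeta$ be a test form on $Q_R$. We extend its coefficients by
\[
Z(x,t)\coloneqq\chi(t/R)\int\phi(y)\,\zeta(x+ty)\,\dd y,
\]
where $\chi$ is a cut-off function supported in $[0,1)$ with $\chi(0)=1$. Since $\zeta$ vanishes outside $Q_R$, we have $\|\zeta\|_{L^{q'}}\le CR^{1/q}[\zeta]_{W^{1/q,q'}}$. As $1/q=1-1/q'$, the linear extension estimate gives $\|DZ\|_{L^{q'}}\le C[\zeta]_{W^{1/q,q'}}$. We take $V=U$ in \eqref{eq:jac}. The first term vanishes because $U$ is $N$-valued, so that
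\[
|\langle u^*\omega,\zeta\rangle|\le C\|DU\|_{L^p}^j\,[\zeta]_{W^{1/q,q'}} .
\]
Hence $\cJ(u;R)\le C\|DU\|_{L^p}^p$.

\smallskip\noindent\textit{Step 2: the singularities.}
Set $G(x,t)\coloneqq U(x,t)$ for $t>0$, and $G(x,t)\coloneqq v(x,-t)$ for $t<0$. The traces agree, so $G$ is of class $W^{1,p}$ across $t=0$. By Fubini's theorem, for almost every $k$-face $\tau\subset Q_R$ and small $s$, the restriction of $G$ to the $k$-dimensional Lipschitz disc
\[
(\p\tau\times[-s,t_\tau])\cup(\tau\times\{t_\tau\})
\]
is of class $W^{1,p}$. It takes values in $N_\delta$ by \ref{G1}. Applying \ref{F1} to $\Pi\circ G$, we see that $\Pi\circ v(\cdot,s)|_{\p\tau}$ is null-homotopic.

\smallskip\noindent\textit{Step 3: exceptional exponents.}
Let $j=p-1$. For almost every $j$-face $\sigma\subset Q_R$ and small $s$, the map $\Pi\circ G$ is of class $W^{1,p}$ on the $p$-dimensional box $\sigma\times[-s,t_\sigma]$. Its restriction to the boundary of the box is its trace, and is also of class $W^{1,p}$. By \ref{F1}, this restriction is null-homotopic.

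Let $\Psi\colon\sigma\to L(\sigma)$ be a homeomorphism that fixes $\p\sigma$ and is bi-Lipschitz with a dimensional constant. We have just shown that $w=U\circ\Psi$ is homotopic to $u$. Thus $\mathfrak m(u,\sigma)\le C\int_{L(\sigma)}|DU|^j$. Extending $|DU|$ by zero and using Lemma~\ref{lem:hardy}, we obtain
\[
\cM(u;R)\le C\big\|\mathsf L_j|DU|\big\|_{L^p}^p\le C\|DU\|_{L^p}^p .\qedhere
\]
\end{proof}

\subsection{Construction of the extension}
In this subsection $N$ is as in Theorem~\ref{thm:main}, the map $u\in W^{1-1/p,p}(Q_8;N)$ has no topological singularities, and $\cE\coloneqq\cE(u;8)$ is finite. We first extend the Jacobians, which is a linear problem.

\begin{lemma}\label{lem:flux}
Let $1\le j\le k-1$ and $\omega\in\cB_j$. There is a smooth $j$-form $F_\omega$ on $Q_4\times(0,2)$ such that $\int|F_\omega|^{p/j}\le C\cE$ and
\[
\int_\sigma u^*\omega=\int_{L(\sigma)}F_\omega\qquad\text{for almost every $j$-face $\sigma\subset Q_4$ with $t_\sigma<2$.}
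\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:faces}, $T\coloneqq u^*\omega$ is closed. With $A_y(x,t)\coloneqq x+ty$, we set
\[
F_\omega\coloneqq\int\phi(y)\,A_y^*T\,\dd y .
\]
The coefficients of $F_\omega$ are finite sums of functions $f(x,t)=\int\psi(y)T_I(x+ty)\,\dd y$ with $\psi\in C_c^\infty(Q_1)$. These are well defined and smooth for any distribution $T$. By mollifying $T$, we see that $F_\omega$ is closed.

We estimate $f$ by duality. Let $q=p/j$ and $\chi\in C_c^\infty(Q_4\times(0,2))$, and put $\psi_t\coloneqq t^{-n}\psi(\cdot/t)$. Then
\[
\int f\chi=\langle T_I,Z(\cdot,0)\rangle,\qquad\text{where}\quad Z(\cdot,s)\coloneqq\int_s^\infty\psi_t*\chi(\cdot,t)\,\dd t .
\]
The function $Z(\cdot,0)$ is supported in $Q_6$, and
\[
\|DZ(\cdot,s)\|_{L^{q'}}\le C\|\chi(\cdot,s)\|_{L^{q'}}+C\int_s^\infty\|\chi(\cdot,t)\|_{L^{q'}}\frac{\dd t}t .
\]
The trace inequality and Hardy's inequality give $[Z(\cdot,0)]_{W^{1/q,q'}}\le C\|\chi\|_{L^{q'}}$. Hence $\|f\|_{L^q}\le C\|T\|_{W^{-j/p,p/j}(Q_8)}$.

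By Stokes' theorem, $\int_{\sigma\times\{s\}}F_\omega$ equals the integral of $F_\omega$ over the part of $L(\sigma)$ above height $s$. As a function of $x_\sigma$, it therefore converges in $L^1_{\mathrm{loc}}$ to $\int_{L(\sigma)}F_\omega$ as $s\to0$. On the other hand, the restriction of $F_\omega$ to height $s$ is a mollification of $T$. So the limit is the distribution described in Lemma~\ref{lem:faces}.
\end{proof}

We now introduce the Whitney decompositions. Given $1<\lambda<2$ and $a\in[0,\lambda)^n$, let $P\subset Q_3$ be the union of the cubes $a+\lambda(z+[0,1]^n)$, $z\in\Z^n$, that meet $Q_1$. The \emph{grid} with parameters $(a,\lambda)$ is the family of all faces
\[
a+2^{-i}\lambda(z+[0,1]^I)\subset P,\qquad i\ge0,\quad z\in\Z^n,\quad I\subset\{1,\dots,n\}.
\]
A property of almost every face holds for all the faces of almost every grid. We use this below without further mention. To each face $\sigma$ of the grid we attach a horizontal and a vertical cell,
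\[
\bar\sigma\coloneqq\sigma\times\{t_\sigma\},\qquad\hat\sigma\coloneqq\sigma\times[t_\sigma/2,t_\sigma].
\]
These cells form a locally finite decomposition of $P\times(0,\lambda]$, whose $j$-skeleton we denote by $X^j$.

A \emph{majorant} is a Borel function $g\ge0$ on $\R^d_+$ that does not depend on the grid and satisfies $\|g\|_{L^p}^p\le C\cE$. For example, $h$ is a majorant, and so is $|F_\omega|^{1/j}$ extended by zero.

\begin{lemma}\label{lem:skeleton}
For each $1\le j\le k$ there is a majorant $g_j$ with the following property. For almost every grid there is a map $U\colon X^j\to N$, Lipschitz on each cell, such that for every face $\sigma$ of the grid
\begin{equation}\label{eq:ind}
|DU|+|Dv|+t_\sigma^{-1}|U-v|\le g_j(\sigma)\qquad\text{on the cells of $X^j$ contained in }\hat\sigma .
\end{equation}
\end{lemma}

\begin{proof}
At each vertex of $X^0$ we let $U$ be a point of $N$ nearest to $v$. These values will never be changed. It is then enough to find a majorant $g$ such that $|DU|\le g(\rho)$ on each cell $\bar\rho$ or $\hat\rho$ of $X^j$. Indeed, by \eqref{eq:h}, estimate \eqref{eq:ind} follows with $g_j=C(h+\mathsf Sg)$.

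For $j=1$ we join the vertices by minimizing geodesics, and $g=Ch$ works. Assume now that $U$ has been constructed on $X^j$ for some $1\le j\le k-1$. We modify it on the horizontal $j$-cells and then extend it to $X^{j+1}$. If $j=1$, all the classes defined in Step~1 vanish and Steps~2 and~3 are not needed.

\smallskip\noindent\textit{Step 1: the corrections.}
For a $j$-face $\rho$, let $o(\rho)\in\pi_j(N)$ be the class of $U|_{\p\hat\rho}$. Base points play no role, since $N$ is simply connected. By \eqref{eq:gap} and \eqref{eq:ind},
\begin{equation}\label{eq:o}
\|o(\rho)\|\le Ct_\rho\,g_j(\rho).
\end{equation}
Fix a $j$-face $\sigma$ and put $s_i\coloneqq2^{-i}t_\sigma$. Since $j+1\le p$, property \eqref{eq:summable} holds for $g_j$. Therefore $o(\rho)=0$ for all but finitely many $\rho\preceq\sigma$, and
\begin{equation}\label{eq:close}
\sup\big\{|U-v|(z):\ z\in X^j\cap(\sigma\times(0,s_i])\big\}\to0\qquad\text{as }i\to\infty .
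\end{equation}
We define
\[
c(\sigma)\coloneqq\sum_{\rho\preceq\sigma}o(\rho)\in\pi_j(N).
\]
By the homotopy addition theorem, $c(\sigma)$ is the class of the restriction of $U$ to $\p(\sigma\times[s_i,t_\sigma])$ for all large $i$.

\smallskip\noindent\textit{Step 2: the homological part of $c(\sigma)$.}
The wall $\p\sigma\times(0,t_\sigma]$ is the union of the cells $\hat\rho$ with $\rho\preceq\sigma'$, where $\sigma'$ runs over the $(j-1)$-faces of $\sigma$. Hence
\begin{equation}\label{eq:lid}
\int_{L(\sigma)}\Big(|DU|^j+\sum_{\omega\in\cB_j}|F_\omega|\Big)\le\big(t_\sigma\,g'(\sigma)\big)^j,
\end{equation}
where
\[
g'\coloneqq C\Big(g_j+\mathsf S\mathsf H_{j-1}g_j+\sum_{\omega\in\cB_j}\mathsf L_j\big(|F_\omega|^{1/j}\big)\Big).
\]
Since $j<p$, Lemma~\ref{lem:hardy} shows that $g'$ is a majorant.

Let $\omega\in\cB_j$. By \eqref{eq:close}, for large $i$ the affine homotopy between $U$ and $v$ on $\sigma\times\{s_i\}$ stays in $N_\delta$, where $\bar\omega$ is closed. Stokes' theorem and \eqref{eq:ind} give
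\[
\bigg|\int_{\sigma\times\{s_i\}}(U^*\omega-v^*\bar\omega)\bigg|
\le C\int_{\p\sigma\times\{s_i\}}|U-v|\,(|DU|+|Dv|)^{j-1}
\le C\sum_{\sigma'}\sum_{\substack{\rho\preceq\sigma'\\ t_\rho=s_i}}\big(t_\rho\,g_j(\rho)\big)^j .
\]
The right-hand side tends to zero, because each $\mathsf H_{j-1}g_j(\sigma')$ is finite. We integrate $U^*\omega$ over $\p(\sigma\times[s_i,t_\sigma])$ and let $i\to\infty$. By Lemmas~\ref{lem:faces} and~\ref{lem:flux},
\[
\langle\omega,\Hur c(\sigma)\rangle=\int_{L(\sigma)}U^*\omega-\int_\sigma u^*\omega=\int_{L(\sigma)}(U^*\omega-F_\omega).
\]
Together with \eqref{eq:lid}, this yields
\begin{equation}\label{eq:hur}
|\Hur c(\sigma)|^{1/j}\le Ct_\sigma\,g'(\sigma).
\end{equation}

\smallskip\noindent\textit{Step 3: the size of $c(\sigma)$.}
We claim that there is a majorant $g''$ such that
\begin{equation}\label{eq:c}
\|c(\sigma)\|\le t_\sigma\,g''(\sigma).
\end{equation}
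If $j+1<p$, then Lemma~\ref{lem:top}\,\ref{top2}, \eqref{eq:o} and \eqref{eq:hur} give \eqref{eq:c} with $g''=C(\mathsf H_jg_j+g')$. This is a majorant by Lemma~\ref{lem:hardy}.

If $j+1=p$, then $p=k\le d$. If $p$ is not exceptional, $\Hur$ is injective on $\pi_j(N)$, and we can take $g''=Cg'$.

Suppose finally that $j+1=p$ is exceptional, and let $w$ be a competitor for $\mathfrak m(u,\sigma)$. By \ref{G2} and \eqref{eq:close}, $U$ extends continuously to $L(\sigma)$, with values $u$ on $\p\sigma\times\{0\}$. So $w$ and $U$ define a continuous $W^{1,j}$ map $f$ on $\p(\sigma\times[0,t_\sigma])$. For large $i$, the class of $f$ is the sum of $c(\sigma)$ and the class of the map formed by $w$ and $U|_{L_{s_i}(\sigma)}$. By \eqref{eq:close}, the latter map is homotopic to the one formed by $w$ and $\Pi\circ v|_{L_{s_i}(\sigma)}$, which is null-homotopic. Thus $[f]=c(\sigma)$. The $j$-energy is scale invariant, so Lemma~\ref{lem:top}\,\ref{top3} and \eqref{eq:lid} give
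\[
\|c(\sigma)\|\le Ct_\sigma\,g'(\sigma)+C\,\mathfrak m(u,\sigma)^{1/j}.
\]
By the definition of $\cM$, the quantity $\mathfrak m(u,\sigma)^{1/j}/t_\sigma$ is bounded by a majorant. This proves \eqref{eq:c}.

\smallskip\noindent\textit{Step 4: extension to the vertical cells.}
On each horizontal $j$-cell $\bar\sigma$ with $c(\sigma)\ne0$ we modify $U$ as follows. We precompose it with a $C$-Lipschitz self-map of $\bar\sigma$ that fixes the boundary and collapses the concentric cube of half the size to the center. In that cube we insert a rescaled, almost optimal representative of $-c(\sigma)$, joined along a geodesic to the value of $U$ at the center. Since $\|c(\sigma)\|\ge c_0$, the new map satisfies
\[
|DU|\le C\big(g_j(\sigma)+g''(\sigma)\big)\qquad\text{on }\bar\sigma .
\]
The bottom of $\hat\sigma$ consists of the cells $\bar\rho$ with $\rho\preceq\sigma$ and $t_\rho=t_\sigma/2$. After all the modifications, the class of $U|_{\p\hat\sigma}$ is therefore
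\[
o(\sigma)-c(\sigma)+\sum_{\rho\preceq\sigma,\ t_\rho=t_\sigma/2}c(\rho)=0 .
\]
By Lemma~\ref{lem:top}\,\ref{top1}, $U$ extends to $\hat\sigma$ with $|DU|\le g(\sigma)$, where $g\coloneqq C\,\mathsf S(g_j+g'')$. For $j=1$ we take $g''=0$.

\smallskip\noindent\textit{Step 5: extension to the horizontal cells.}
Let $\tau$ be a $(j+1)$-face, and put $s_i\coloneqq2^{-i}t_\tau$. The map $U$ is now defined on $\p\tau\times(0,t_\tau]$, so $U|_{\p\bar\tau}$ is homotopic to $U|_{\p\tau\times\{s_i\}}$. For large $i$ the latter map was not modified in Step~4. By \eqref{eq:close}, it is homotopic to $\Pi\circ v(\cdot,s_i)|_{\p\tau}$. This map is null-homotopic, by \ref{G1} if $j+1<k$ and by the absence of topological singularities if $j+1=k$. Lemma~\ref{lem:top}\,\ref{top1} extends $U$ to $\bar\tau$ with $|DU|\le g(\tau)$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\ref{main2}]
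Let first $R<\infty$. By scaling we may assume that $R=1$. For each grid consider
\[
\Sigma(a,\lambda)\coloneqq\sum_{\dim\sigma=n}t_\sigma^d\,g_k(\sigma)^p .
\]
The average of $\Sigma$ over $a\in[0,\lambda)^n$ is at most $\sum_{i\ge0}2^{-i}\lambda\,\|g_k(\cdot,2^{-i}\lambda)\|_{L^p}^p$. The integral of this sum over $(1,2)$ with respect to $\dd\lambda/\lambda$ is at most $\|g_k\|_{L^p}^p$. We can thus choose a grid to which Lemma~\ref{lem:skeleton} applies and for which $\Sigma\le C\cE$.

Let $U\colon X^k\to N$ be the corresponding map. If $k<d$, we extend it successively to the cells of dimension $k+1,\dots,d$, by making it constant on the rays from the center of each cell. Since $p<k+1$, this homogeneous extension is of class $W^{1,p}$, and the average of $|DU|^p$ over such a cell is at most $C$ times its average over the boundary (see \cite{Be91}). The values of $U$ on each $d$-cell $\hat\sigma$ are already taken on $\hat\sigma\cap X^k$. Hence \eqref{eq:ind} gives
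\[
\int_{\hat\sigma}\Big(|DU|^p+\frac{|U-v|^p}{t^p}\Big)\le Ct_\sigma^d\,g_k(\sigma)^p .
\]
Summing over $\sigma$, we find that $U\in W^{1,p}(Q_1^+;N)$ has energy at most $C\cE$, and that $(U-v)/t\in L^p$. The latter implies $\Tr U=\Tr v=u$.

For $R=\infty$, we apply the result on the cubes $Q_m$ and extract a subsequence of the extensions that converges weakly on each bounded box as $m\to\infty$. The constraint and the trace pass to the limit, and the energy is lower semicontinuous.
\end{proof}

\subsection{Application: filling a hole}
We return to the setting of \cite[Section~4]{GHP}. Let $M\subset\R^d$ be the closure of a smooth bounded domain. The comparison made there between extensions from a collar and extensions from $\p M$ hinges on which boundary data extend to the collar. We can now describe them.

\begin{corollary}\label{cor:hole}
Let $N$ be as in Theorem~\ref{thm:main}. A map $f\in W^{1-1/p,p}(\p M;N)$ has an $N$-valued $W^{1,p}$ extension to a collar of $\p M$ if and only if every point of $\p M$ is the center of a smooth local parametrization $\Psi\colon Q_1\to\p M$ such that $f\circ\Psi$ has no topological singularities and $\cE(f\circ\Psi;1)<\infty$.
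\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, the condition is equivalent to the existence of an extension near each point of $\p M$. By \cite[Theorem~1.1]{VS24b}, a map that extends over each set of a finite open covering of $\p M$ extends to the whole collar.
\end{proof}

For $p<d$, the map $f$ extends to all of $M$ if and only if it extends to a collar and its restriction to a generic $(k-1)$-skeleton of $\p M$ is homotopic in $\mathrm{VMO}$ to the restriction of a continuous map on the $k$-skeleton of $M$; see \cite{Is03} and \cite[Theorem~1.4]{VS24b}. With this purely topological condition, Corollary~\ref{cor:hole} determines the range of the trace operator on $W^{1,p}(M;N)$.

\section{Sharpness of the Jacobian criterion}\label{sec:sharp}

We say that the \emph{Jacobian criterion holds} if every $u\in W^{1-1/p,p}(\R^n;N)$ with no topological singularities and with $\cJ(u;\infty)<\infty$ is a trace.

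\begin{theorem}\label{thm:sharp}
Let $N$ be simply connected, of dimension $\nu\ge2$, and let $2\le p<d$.
\begin{enumerate}[label=(\roman*)]
\item\label{sharp1} If $p$ is exceptional, the Jacobian criterion fails.
\item\label{sharp2} If $N$ is formal and $p\ge\nu+1$ is not exceptional, the Jacobian criterion holds if and only if $N$ is scalable.
\end{enumerate}
\end{theorem}

Simply connected closed $4$-manifolds are formal. They are scalable exactly when the positive and the negative index of the intersection form are both at most $3$ \cite{BM22,BGM}. This gives the example in the introduction.

We use two interpolation inequalities. If $u$ is smooth and equal to $y_0$ outside a compact set, $\theta$ is a smooth compactly supported $(j-1)$-form, and $q=p/j$, then
\begin{equation}\label{eq:interp}
[u]_\infty^p\le C\|u-y_0\|_{L^p}\|Du\|_{L^p}^{p-1},\qquad
\|\dd\theta\|_{W^{-1/q,q}(\R^n)}\le C\|\theta\|_{L^q}^{1/q}\|\dd\theta\|_{L^q}^{1-1/q}.
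\end{equation}
The first is classical. For the second, we split a test form $\zeta$ into its mollification at scale $\veps$ and a remainder. This gives
\[
|\langle\dd\theta,\zeta\rangle|\le C\big(\veps^{1/q-1}\|\theta\|_{L^q}+\veps^{1/q}\|\dd\theta\|_{L^q}\big)[\zeta]_{W^{1/q,q'}},
\]
and we optimize in $\veps$. As in \cite{Be14,MiVS21}, the failure of an estimate produces a counterexample by gluing.

\begin{lemma}\label{lem:glue}
Let $p<d$ and suppose that the Jacobian criterion holds. Let $u_m\in C^\infty(\R^n;N)$ be equal to $y_0$ outside $Q_1$, and assume that $\cJ(u_m;\infty)\le Ca_m$ with $a_m\ge1$. Then $\sup_m\Ext(u_m;2)/a_m<\infty$.
\end{lemma}

\begin{proof}
Otherwise we may assume that $\Ext(u_m;2)\ge4^ma_m$. Define $\veps_m$ by $\veps_m^{d-p}a_m=2^{-m}$, so that $\sum_m\veps_m<\infty$. Choose points $x_m$ on the positive first axis, decreasing to $0$, such that the cubes $x_m+\veps_mQ_2$ are disjoint. Let $u(x)=u_m((x-x_m)/\veps_m)$ on the $m$-th cube, and $u=y_0$ elsewhere.

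The $m$-th piece has $\cJ\le C2^{-m}$. The triangle inequality for each seminorm and the continuity of $u\mapsto u^*\omega$ give $\cJ(u;\infty)<\infty$. The map $u$ is smooth away from the origin. If $k<n$, almost every $k$-face avoids the origin. If $k=n$, we note that $u$ is constant on the boundaries of arbitrarily small cubes centered at the origin. In both cases $u$ has no topological singularities. But any extension has energy at least $\veps_m^{d-p}\Ext(u_m;2)\ge2^m$ for every $m$, a contradiction.
\end{proof}

\subsection{The case of an exceptional exponent}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}\,\ref{sharp1}]
Let $j=p-1$. Choose a smooth map $f\colon\R^j\to N$, equal to $y_0$ outside the unit ball, whose class $\alpha$ is a nonzero element of the kernel of $\Hur$. For each $\omega\in\cB_i$ with $1\le i\le j$, the form $f^*\omega$ has a compactly supported primitive. For $i<j$ this is automatic, and for $i=j$ it holds because $\int f^*\omega=0$.

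Let $G\colon\R^n\to\R^j$ be a smooth map that equals $(x_1,\dots,x_j)$ on $Q_{1/2}$ and a constant unit vector outside $Q_1$. Let $b$ be a regular value of $G$ with $|b|<1/8$, and set $u_\veps\coloneqq f((G-b)/\veps)$ for small $\veps$. Outside a set of measure $C\veps^j$ we have $u_\veps=y_0$. Moreover $|Du_\veps|\le C/\veps$, and $u_\veps^*\omega=\dd\theta$ for a form $\theta$ supported in that set with $|\theta|\le C\veps^{1-i}$. Since $j=p-1$, \eqref{eq:interp} gives $\cJ(u_\veps;\infty)\le C$.

Now let $4\veps<t<1/4$. Consider the faces $\sigma=x+t[0,1]^{\{1,\dots,j\}}\subset Q_{1/2}$ whose projection to $\R^j$ contains the ball $B_\veps(b)$. The corresponding points $x$ fill a set of measure at least $t^j/C$. On each of these faces $u_\veps$ represents $\alpha$, so $\mathfrak m(u_\veps,\sigma)\ge1/C$ by \ref{F2}. Theorem~\ref{thm:main}\,\ref{main1}, which was proved for every target, yields
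\[
C\,\Ext(u_\veps;2)\ge\cM(u_\veps;1)\ge\frac1C\int_{4\veps}^{1/4}\frac{\dd t}t\to\infty .
\]
We conclude by Lemma~\ref{lem:glue}.
\end{proof}

\subsection{The case of a formal target}
We need two results of Berdnikov, Guth and Manin on a formal, simply connected, closed $\nu$-manifold $N$. First, for arbitrarily large integers $\ell$ there is a self-map that induces multiplication by $\ell^i$ on each $H^i(N;\R)$ and has Lipschitz constant at most $C\ell(\log\ell)^C$ \cite[Section~3]{BGM}. Second, $N$ is scalable if the algebra $H^*(N;\R)$ embeds in $\Lambda^*\R^\nu$ \cite[Theorem~C]{BGM}. The limit argument in Step~2 below follows an idea of \cite{BM22}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\,\ref{sharp2}]
If $N$ is scalable, the criterion holds by Theorem~\ref{thm:main}. Assume conversely that it holds.

\smallskip\noindent\textit{Step 1: test maps.}
Take one of the above self-maps $r$. Up to a bounded factor in the Lipschitz constant, we may assume that it is smooth and fixes $y_0$. We fix $\ell$ so large that the Riemannian Lipschitz constant $A$ of $r$ satisfies $A^{1-1/p}<\ell$.

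Note that $n>\nu$. There are a smooth map $\psi\colon\R^n\to N$, equal to $y_0$ outside $Q_1$, and a test form $\zeta$ on $Q_1$ such that
\begin{equation}\label{eq:fibre}
\int\psi^*\beta\wedge\zeta=\int_N\beta\qquad\text{for every $\nu$-form $\beta$ on $N$.}
\end{equation}
Indeed, cover $N$ by finitely many oriented charts. On as many disjoint small cubes, let $\psi$ be the projection to the first $\nu$ variables followed by a rescaled chart. On each cube, let $\zeta$ be the pullback of the corresponding function of a partition of unity, times a bump form of unit integral in the remaining variables.

Set $u_m\coloneqq r^m\circ\psi$. By \eqref{eq:interp}, $[u_m]_\infty^p\le CA^{m(p-1)}\le C\ell^{mp}$. Let $\omega\in\cB_j$, so that $j\ge2$, and write $r^*\omega=\ell^j\omega+\dd\eta$. By induction,
\[
u_m^*\omega=\ell^{jm}\psi^*\omega+\sum_{i=0}^{m-1}\ell^{j(m-1-i)}\,\dd(u_i^*\eta).
\]
The form $\psi^*\omega$ has a compactly supported primitive, because $j<n$. By \eqref{eq:interp}, the $W^{-j/p,p/j}$ norm of $\dd(u_i^*\eta)$ is at most $CA^{ij(1-1/p)}$. Summing the geometric series, we get $\cJ(u_m;\infty)\le C\ell^{mp}$. Lemma~\ref{lem:glue} now provides extensions $U_m\in W^{1,p}(Q_2^+;N)$ of $u_m$ such that $\ell^{-m}\|DU_m\|_{L^p}$ is bounded.

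\smallskip\noindent\textit{Step 2: the limit.}
For a closed $j$-form $\omega$ on $N$, the forms $\ell^{-jm}U_m^*\omega$ are bounded in $L^{p/j}$. They are closed, because $j+1\le p$. If $\omega=\dd\eta$, they tend to zero as distributions, since $\ell^{-jm}U_m^*\eta\to0$ in $L^1$. Along a subsequence, their weak limits thus define a linear map $\Phi$ on $H^*(N;\R)$. The wedge product of closed forms is weakly continuous in these spaces \cite{RRT}. Hence $\Phi(\omega\wedge\omega')=\Phi(\omega)\wedge\Phi(\omega')$ almost everywhere, whenever the total degree is at most $\nu$.

Let $\beta$ be a $\nu$-form with $\int_N\beta=1$. By \eqref{eq:fibre}, $\langle u_m^*\beta,\zeta\rangle=\ell^{\nu m}$. Formula \eqref{eq:jac} with $V=U_m$ gives $\int\Phi(\beta)\wedge\dd Z=\pm1$. We can therefore choose a point where $\Phi(\beta)\ne0$ and the product rules hold, and then a $\nu$-plane on which $\Phi(\beta)$ does not vanish. Restriction to this plane gives an algebra homomorphism $H^*(N;\R)\to\Lambda^*\R^\nu$ that is nonzero in degree $\nu$. It is injective by Poincar\'e duality, so $N$ is scalable.
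\end{proof}

\section{Conclusions and open cases}\label{sec:concl}

For the usual compact order parameter spaces, Theorem~\ref{thm:main} and Corollary~\ref{cor:cover} describe the traces and their extension energy for every $p\ge2$. Away from the exceptional exponents, only a lifting, a topological condition and finitely many Jacobians are involved.

Two classes of targets are not covered. The first consists of the simply connected manifolds whose $k$-skeleton is not scalable, which requires $k\ge4$. Our conditions remain necessary for them, but Theorem~\ref{thm:sharp} shows that they can fail to be sufficient. Its proof suggests that a criterion has to take into account the multiplicative relations between the extended Jacobians. The second class consists of the targets with a general infinite fundamental group, where one expects the isoperimetric inequalities of the universal covering to play a role.

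\appendix
\section{Lipschitz estimates in homotopy groups}\label{app}

\subsection*{Proof of Lemma~\ref{lem:top}}
Write $Y\coloneqq N^{(k)}$. The inclusion $Y\subset N$ induces isomorphisms on $\pi_j$ for $j\le k-1$.

We begin with \ref{top1}. If $L$ is small, the map takes values in a chart, where we extend it as a cone. Otherwise $L+1\le CL$. By quantitative simplicial approximation \cite[Proposition~2.1]{CDMW}, a $C(L+1)$-Lipschitz homotopy deforms the map into $Y$. It is null-homotopic there, and we conclude by Theorem~\ref{thm:BM}.

Assertions \ref{top2} and \ref{top3} are trivial for $j=1$, so let $j\ge2$. We use standard facts on minimal models \cite{Su77,FHT}. Since $Y$ is formal, its real minimal model $(\Lambda V,\dd)$ has a second grading $V=\bigoplus_{s\ge0}V_s$ such that $\dd$ lowers $s$ by one and the cohomology is concentrated in $s=0$ \cite{HS79}. The \emph{weight} of a bihomogeneous element is its degree plus $s$. Weights add under products and are preserved by $\dd$.

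The spaces $Y$ and $N$ have the same $(k-1)$-th Postnikov stage. So there is a morphism $\mu$ from $\Lambda V^{\le k-1}$ to the smooth forms on $N$, which identifies $V^j$ with $\operatorname{Hom}(\pi_j(N),\R)$. Choose a basis $\xi_1,\dots,\xi_m$ of $V^j$ with weights $w_1,\dots,w_m\ge j$, and set
\[
|\alpha|_w\coloneqq\max_{1\le a\le m}|\xi_a(\alpha)|^{1/w_a},
\]
with $|\alpha|_w=0$ if $m=0$. We shall prove that
\begin{equation}\label{eq:box}
|[f]|_w\le C\big(1+\|Df\|_{L^j}\big),\qquad\|\alpha\|\le C\big(1+|\alpha|_w\big).
\end{equation}
The first bound is of the type introduced by Gromov \cite{Gr99} and, for Sobolev maps, by Hardt and Rivi\`ere \cite{HR08}. The second is a form of the distortion theorem of \cite{BM22}. We give the proofs because we need the same weights in both.

\subsubsection*{The first bound in \eqref{eq:box}}
By approximation, we may assume that $f\colon\Sp^j\to N$ is smooth. Put $E\coloneqq1+\|Df\|_{L^j}$. We say that a form $\theta=\theta'(t)+\dd t\wedge\theta''(t)$ of degree $i\ge2$ on $\Sp^j\times[0,1]$ has \emph{size} $w$ if
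\[
\|\theta'(t)\|_{L^{j/i}}+\|\theta''(t)\|_{L^{j/(i-1)}}\le CE^w\qquad\text{for all }t .
\]
By H\"older's inequality, sizes add under products. We construct a morphism $\Phi$ from $\Lambda V^{<j}$ to the forms on $\Sp^j\times[0,1]$. It will equal $f^*\mu$ at $t=0$, vanish on the generators at $t=1$, and map elements of weight $w$ to forms of size $w$.

Let $\xi$ be a generator of degree $i\le j$ and weight $w$. Its differential involves only generators of lower degree. By induction, $\theta\coloneqq\Phi(\dd\xi)$ is defined, closed, and of size $w$. The form
\[
\gamma(t)\coloneqq f^*\mu(\xi)+\int_0^t\theta''(s)\,\dd s
\]
satisfies $\dd\gamma=\theta$ on the cylinder. It has size $w$, because $w\ge i$. Since $\theta'(1)=0$, the form $\gamma(1)$ is closed on $\Sp^j$.

If $i<j$, Hodge theory and the Sobolev inequality provide a form $b$ with $\dd b=\gamma(1)$ and $\|b\|_{L^{j/(i-1)}}\le C\|\gamma(1)\|_{L^{j/i}}$. We set $\Phi(\xi)\coloneqq\gamma-\dd(tb)$, which has the required properties.

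If $i=j$, we set $\Phi(\xi)\coloneqq\gamma$. This gives a homotopy from $f^*\mu$ to a morphism that vanishes on $V^{<j}$ and sends $\xi$ to $\gamma(1)$. Hence $|\xi([f])|=|\int_{\Sp^j}\gamma(1)|\le CE^w$.

\subsubsection*{The second bound in \eqref{eq:box}}
An endomorphism of $\Lambda V$ that induces the identity in cohomology is unipotent on each $V^i$. This follows by induction on $i$ from the natural exact sequence
\[
H^i(\Lambda V)\to V^i\to H^{i+1}(\Lambda V^{<i}).
\]
The automorphism that multiplies the elements of weight $w$ by $\ell^w$ acts on cohomology in the same way as $r_\ell$. Hence the determinant of $(r_\ell)_*$ on $\pi_j(Y)\otimes\R$ is $\ell^{w_1+\dots+w_m}$.

Fix $e_1,\dots,e_m\in\pi_j(Y)$ that form a basis of $\pi_j(Y)\otimes\R$. Then $\|(r_\ell)_*e_b\|\le C\ell$. By the first bound in \eqref{eq:box}, the matrix $\big(\ell^{-w_a}\xi_a((r_\ell)_*e_b)\big)_{a,b}$ is bounded uniformly in $\ell$. Its determinant is a nonzero constant, so its inverse is bounded too.

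Let $\kappa>0$ be small, and suppose that $L\coloneqq|\alpha|_w$ is large in terms of $\kappa$. Choose an admissible $\ell\in[\kappa L/C,\kappa L]$. In $\pi_j(Y)\otimes\R$ we can write $\alpha=\sum_b\beta_b(r_\ell)_*e_b$ with $|\beta_b|\le C(\kappa)$. The class
\[
\alpha'\coloneqq\alpha-\sum_b\lfloor\beta_b\rfloor(r_\ell)_*e_b
\]
satisfies $|\alpha'|_w\le C\ell$, with $C$ independent of $\kappa$. We fix $\kappa$ so that $|\alpha'|_w\le L/2$. Moreover, $\|\alpha\|\le\|\alpha'\|+CL$. We iterate until $|\cdot|_w$ falls below a fixed threshold. Only finitely many classes lie below it, since $\pi_j(N)$ is finitely generated. Summing the geometric series gives the bound.

\subsubsection*{Conclusion}
Assertion \ref{top3} follows from \eqref{eq:box} and \ref{F2}. For \ref{top2}, let $\alpha=\sum_i\alpha_i\ne0$. If $w_a=j$, then $\xi_a$ is closed, and so $|\xi_a(\alpha)|\le C|\Hur\alpha|$. If $w_a\ge j+1$, then \eqref{eq:gap} and \eqref{eq:box} give
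\[
|\xi_a(\alpha)|\le C\sum_i\|\alpha_i\|^{w_a}\le C\Big(\sum_i\|\alpha_i\|^{j+1}\Big)^{w_a/(j+1)}.
\]
We insert these bounds in the second inequality of \eqref{eq:box}. The additive constant is absorbed, because some $\alpha_i$ is nonzero.

Finally, suppose that $\Hur$ is injective. Then it embeds $\pi_j(N)$ in the lattice of integral classes. Hence $1+\max_a|\xi_a(\alpha)|\le C|\Hur\alpha|$ for $\alpha\ne0$. Since $w_a\ge j$, we obtain $\|\alpha\|\le C|\Hur\alpha|^{1/j}$. \qed

\end{document}
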